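\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Oscr}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Esf}{\mathsf E}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\uPerf}{\mathcal P\mathrm{erf}}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
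\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}

\title{Non-Fourier-Mukai functors with optimal higher coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that in characteristic zero every smooth projective variety of
dimension $m\ge 2$ admits a non-Fourier-Mukai functor, with smooth
projective target, which lifts to an $A_{m+1}$-functor. The bound is best
possible, since every $A_{m+2}$-functor out of $\PP^m$ is Fourier-Mukai.
\end{abstract}
\maketitle

\section{Introduction}
We work over a field $k$. By a theorem of Orlov \cite{Or1}, fully faithful
exact functors between derived categories of smooth projective varieties
are Fourier-Mukai. Rizzardo, Van den Bergh and Neeman \cite{RVN} showed
that this fails for general exact functors. Raedschelders, Rizzardo and
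Van den Bergh \cite{RRV} then produced a non-Fourier-Mukai functor out of
every smooth projective scheme of dimension $\ge3$ with a tilting bundle.
Other examples are due to Vologodsky \cite{Vo}, to K\"ung \cite{Ku1,Ku2},
and recently to Canonaco and Ornaghi \cite{CO}, who found such functors
between $\PP^2$ and $\PP^1$.

Here we ask how close a non-Fourier-Mukai functor can come to being
Fourier-Mukai. A functor is Fourier-Mukai precisely when it lifts to an
$A_\infty$-functor $(f_1,f_2,\ldots)$ between DG-enhancements. Keeping only
the first $n$ components and the first $n$ equations gives the notion of
an \emph{$A_n$-functor}, and we look for the largest possible $n$. Our
main result needs no tilting bundle and includes surfaces.

\begin{theorem}[see \S\ref{sec:proof}]\label{th:main}
Suppose that $k$ has characteristic zero. For every smooth projective
scheme $X$ of dimension $m\ge2$ there are a smooth projective scheme $Y$
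and an exact functor
\[
F:D^b(\coh(X))\to D^b(\coh(Y))
\]
which lifts to an $A_{m+1}$-functor but is not Fourier-Mukai.
\end{theorem}

The next result shows that $m+1$ cannot be replaced by $m+2$, for any $m$.

\begin{theorem}[see Appendix \ref{sec:lift}]\label{th:lift}
Let $X$, $Y$ be smooth projective schemes over an arbitrary field and let
$F:D^b(\coh(X))\to D^b(\coh(Y))$ lift to an $A_n$-functor. Then $F$ is
Fourier-Mukai in each of the following cases.
\begin{enumerate}
\item The sheaf $\Oscr_\Delta$ on $X\times X$ has a resolution of length
$d$ by direct sums of box products of vector bundles, and $n\ge d+2$.
\item $n\ge 4\dim X+3$.
\end{enumerate}
\end{theorem}

In characteristic zero, resolutions with $d=\dim X$ exist for projective
spaces \cite{Be}, Grassmannians \cite{Ka} and smooth projective toric
varieties \cite{HHL}. For these the answer is therefore complete.

\begin{corollary}
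Let $k$ have characteristic zero and let $X$ be a product of Grassmannians
and smooth projective toric varieties, of dimension $m\ge2$. Then $X$ is
the source of a non-Fourier-Mukai functor which lifts to an $A_n$-functor
if and only if $n\le m+1$.
\end{corollary}

For comparison, take $X=\PP^m$. The obstruction in \cite{RRV} is visible
on the tilting bundle $\bigoplus_{i=0}^m\Oscr(i)$. On the directed category
formed by its summands every $A_m$-functor is an $A_\infty$-functor, so
the functor of loc.\ cit.\ does not lift to an $A_m$-functor. The functors
of \cite{CO} are obstructed on path algebras of quivers, so by
Proposition \ref{prop:lift} they do not lift to $A_3$-functors. In
contrast, the functor $F$ of Theorem \ref{th:main} becomes Fourier-Mukai
after precomposition with any Fourier-Mukai functor out of $\PP^{m-1}$.
Functors which are $A_{n-1}$ but not $A_n$ appeared earlier, outside the
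smooth projective setting, in \cite{RV2}.

For the proof we construct a Hochschild cycle of length one which is a
boundary, but only of chains of length at least $m+2$. It originates in a
finite dimensional algebra and is carried to $X$ by Goodwillie's theorem
on relative $K$-theory. The idea of drawing obstructions from the
Hochschild (co)homology of a function field comes from \cite{RV1,RV2}, and
that of obtaining $Y$ from Orlov's gluing theorem \cite{Or2} comes from
\cite{RRV}. The limits of our results are stated in
Remarks \ref{rem:char} and \ref{rem:open}.

\section{Preliminaries on $A_n$-functors and Hochschild chains}
\label{sec:prelims}
Gradings are cohomological, Koszul signs are suppressed, and tensor
products over DG-algebras and DG-categories are derived. We pass freely
between $A_\infty$-functors and quasi-functors \cite{COS}. For a
DG-algebra $R$, we let $\uPerf(R)$ be a small pretriangulated DG-category
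of homotopically projective right modules which enhances the perfect
derived category. We take it large enough to receive the DG-functors under
consideration. Restriction identifies the derived categories of bimodules
over $\uPerf(R)$ and over $R$.

\begin{definition}
Let $\fa,\fc$ be DG-categories and $n\ge2$. An \emph{$A_n$-functor}
$f:\fa\to\fc$ consists of a map on objects and strictly unital components
$f_1,\ldots,f_n$ which satisfy the equations of an $A_\infty$-functor on
all words of length $\le n$. If $\fa,\fc$ are pretriangulated, a functor
$F:H^0(\fa)\to H^0(\fc)$ \emph{lifts} to $f$ if $F\cong H^0(f)$ as graded
functors. It is \emph{Fourier-Mukai} if it lifts to an $A_\infty$-functor.
\end{definition}

For smooth projective schemes, isomorphism classes of $A_\infty$-functors
between the enhancements correspond bijectively to isomorphism classes of
kernels, compatibly with the induced exact functors \cite{To,LS}. So this
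is the usual notion of a Fourier-Mukai functor.

An $A_n$-functor $f$ extends multilinearly to sums
$\bigoplus_\alpha U_\alpha\otimes G_\alpha$, where the $U_\alpha$ are
complexes of vector spaces and $G_\alpha\in\fa$. We regard such sums and
their images as modules over $\fa$ and $\fc$ respectively. A \emph{twisted
complex with $d+1$ layers} is a twisted complex
$T=(\bigoplus_{i=0}^dT_i,\delta)$ in which the $T_i$ are such sums and
$\delta$ strictly lowers $i$. Put $f_s=0$ for $s>n$. For $d\le n$, and for
a morphism $h$ of twisted complexes, we set
\[
fT=\Bigl(\bigoplus_i fT_i,\ \sum_s f_s(\delta,\ldots,\delta)\Bigr),\qquad
fh=\sum_{a,b}f_{a+b+1}(\delta^{\otimes a},h,\delta^{\otimes b}).
\]

\begin{lemma}\label{lem:twisted}
Let $f:\fa\to\fc$ be an $A_{d+2}$-functor, $T$ a twisted complex with
$d+1$ layers and $\epsilon:T\to E$ a homotopy equivalence with $E\in\fa$.
\begin{enumerate}
\item For $E'\in\fa$, the map $f:\Hom(T,E')\to\Hom(fT,fE')$ is a chain map.
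\item For closed $a:E\to E'$, the maps $f_1(a)\circ f\epsilon$ and
$f(a\epsilon)$ are homotopic.
\item $f\epsilon$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-zero word contains at most $d$ consecutive letters $\delta$. Hence
(1) only uses the equations for $f$ on words of length $\le d+1$. In (2)
the homotopy is $\sum_b f_{b+2}(a,\epsilon,\delta^{\otimes b})$, and only
words of length $\le d+2$ are used.

For (3) put $C=\cone(\epsilon)$. It has $d+2$ layers and
$fC=\cone(f\epsilon)$. Let $h$ be a contracting homotopy of $C$. The
differential of $fh$ equals $f(\id)=\id$, up to error terms coming from
words $(\delta^{\otimes a},h,\delta^{\otimes b})$ with $a+b\ge d+2$. Since
$h$ raises the layer by at most $d+1$, all error terms strictly lower the
layer. So $fC$ has a null-homotopic automorphism, and it is contractible.
\end{proof}

\begin{corollary}\label{cor:exact}
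An $A_3$-functor between pretriangulated DG-categories induces an exact
functor.
\end{corollary}
\begin{proof}
A triangle $(u,v,w)$ with third vertex $E$ is distinguished when there is a
homotopy equivalence $\epsilon:\cone(u)\to E$ which identifies $v,w$, up
to homotopy, with the canonical inclusion and projection. We have
$f\cone(u)=\cone(f_1u)$. By Lemma \ref{lem:twisted} with $d=1$ and strict
unitality, $f\epsilon$ is such an equivalence for $(f_1u,f_1v,f_1w)$.
\end{proof}

Let $M$ be an $\fa$-bimodule, with $M(E,E')$ contravariant in $E$, and let
$\bar\fa$ be $\fa$ modulo the span of the identities. The normalized
Hochschild complex $C(\fa,M)$ is the sum of the spaces of chains of
\emph{length} $s\ge0$,
\[
C_s=\bigoplus_{E_0,\ldots,E_s}M(E_s,E_0)\otimes\bar\fa(E_{s-1},E_s)
\otimes\cdots\otimes\bar\fa(E_0,E_1)[s].
\]
For $s\ge-1$ we put
\[
H_{\le s}(\fa,M)=H^*(C_{\le s}),\qquad H_{>s}(\fa,M)=H^*(C/C_{\le s}).
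\]
Thus $H_{>-1}$ is the total Hochschild homology $\HH(\fa,M)$, and there
are long exact sequences
\begin{equation}\label{eq:les}
\cdots\to H_{\le s}\to\HH\to H_{>s}\xrightarrow{\partial}H_{\le s}\to\cdots.
\end{equation}
These groups are cohomological functors on the derived category of
bimodules and commute with filtered colimits. A DG-functor $\fb\to\fa$
induces maps from the groups for $\fb$ to those for $\fa$, and we keep the
name $M$ for the restricted bimodule. Unlike $\HH$, the truncated groups
are not Morita invariant.

A morphism of bimodules in the derived category is a \emph{ghost} (resp.\
\emph{injective}) if it is zero (resp.\ injective) on $H^*M(E,E')$ for all
objects $E,E'$. If $M\to P\to N\to M[1]$ is a triangle with $M\to P$
injective, then $N\to M[1]$ is a ghost. The following is a form of the
well-known ghost lemma (cf.\ \cite{Ch}).

\begin{lemma}\label{lem:ghost}
Let $M\to M'$ be a ghost and $a<s$. If $x\in H_{>a}(\fa,M)$ vanishes in
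$H_{>s}(\fa,M)$, then its image vanishes in $H_{>s-1}(\fa,M')$.
\end{lemma}
\begin{proof}
The image of $x$ in $H_{>s-1}(\fa,M)$ comes from
$H^*(C_{\le s}/C_{\le s-1})$. By the K\"unneth formula a ghost is zero on
this group.
\end{proof}

We call a bimodule \emph{elementary} if it is quasi-isomorphic to a direct
sum of bimodules $(E,E')\mapsto U(E)\otimes_kU'(E')$, where $U$, $U'$ are
arbitrary one-sided modules. This property is preserved by restriction
along DG-functors.

\begin{lemma}\label{lem:elementary}
Let $\fa$ be pretriangulated and let $M$ be an iterated extension of $r$
elementary bimodules. Then $H_{>s}(\fa,M)\to H_{>s+r}(\fa,M)$ is zero for
all $s\ge-1$.
\end{lemma}
\begin{proof}
By the long exact sequences we may assume $r=1$ and $M=U\otimes U'$. Up to
quasi-isomorphism $U$ is a filtered colimit of finite cell modules, and
these are quasi-isomorphic to representable ones. So we may assume
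$U=\fa(-,G)$. Inserting $\id_G$ raises the length by one, and it is a
homotopy between the identity of $C(\fa,M)$ and a map with image in $C_0$.
It induces a null-homotopy of $C/C_{\le s}\to C/C_{\le s+1}$.
\end{proof}

\section{Transfer from a finite dimensional algebra}\label{sec:transfer}
From now until the appendix, $k$ has characteristic zero and $X$ is
connected, smooth and projective of dimension $m\ge2$. We let $\fa$ be the
standard DG-enhancement of $D^b(\coh(X))$, on which $H^0(X,\Oscr_X)$ acts
centrally.

Let $V$ be a vector space with basis $u_0,\ldots,u_{m+1}$. Let $B$ be the
linear category with objects $0,\ldots,m-1$ and $B(i,j)=\Sym^{j-i}V$,
which we also view as an algebra. Let $A$ be the path algebra of
$\bullet\to\bullet$, and put
\[
\Lambda=B\otimes A.
\]
The algebras $B$ and $A$ are directed, with $m$ and $2$ vertices. Hence
$\Lambda$ has a bimodule resolution of length $m$ by finite sums of
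bimodules $\Lambda e\otimes e'\Lambda$, with $e,e'$ idempotents.

For a smooth algebra $R$ write $R^!=\RHom_{R^e}(R,R^e)$. The complex
$\Theta=\Lambda^![m]$ has cohomology in degrees $\le0$, and
$H^0(\Theta)=H^{m-1}(B^!)\otimes H^1(A^!)$. The bimodule $H^1(A^!)$ is the
degree one part of the preprojective algebra of $\bullet\to\bullet$. It is
spanned by the reversed arrow, so its tensor square over $A$ is zero.
Therefore
\begin{equation}\label{eq:nil}
\Theta^{\otimes_\Lambda j}\text{ has cohomology in degrees $<0$ for all }j\ge2.
\end{equation}
The purpose of this section is to deduce the following.

\begin{proposition}\label{prop:transfer}
There is a DG-functor $\fa\to\uPerf(\Lambda)$ for which
$\HH(\fa,M)\to\HH(\uPerf(\Lambda),M)$ is surjective for every
$\Lambda$-bimodule $M$.
\end{proposition}

In the next three lemmas the ground field is $\QQ$. Let $\Kinf$ be the
fibre of the Goodwillie-Jones character $K(-)_\QQ\to\HN(-/\QQ)$ from
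non-connective $K$-theory to negative cyclic homology. We use two known
facts.
\begin{enumerate}
\item[(K1)] $\Kinf$ is a localizing invariant. It takes the map
$R\to H^0(R)$ to an equivalence if $R$ has cohomology in degrees $\le0$.
It does the same for surjections of rings with nilpotent kernel
(\cite{Go}, see \cite[Introduction and \S3]{LT}).
\item[(K2)] If $R=R_1\times_{R_3}R_2$ is a homotopy pullback of ring
spectra, then $R'=R_1\otimes_RR_2$ has a ring structure for which the
canonical maps $R_1,R_2\to R'\to R_3$ are ring maps, and every localizing
invariant takes the square $(R,R_1,R_2,R')$ to a pullback
\cite[Main Theorem]{LT}.
\end{enumerate}
Let $\Esf$ be the exterior algebra on generators $\xi_1,\ldots,\xi_m$ of
degree one. The direct sum of an algebra and a bimodule denotes the
trivial square-zero extension.

\begin{lemma}\label{lem:kinf}
The map $(\Lambda\oplus\Theta[-1])\otimes\Esf\to\Lambda\otimes\Esf$ induces
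an equivalence on $\Kinf$.
\end{lemma}
\begin{proof}
The algebra $R=\Lambda\oplus\Theta[-1]$ is the homotopy pullback
$\Lambda\times_{\Lambda\oplus\Theta}\Lambda$. The bar construction relative
to $\Lambda$ gives
$R'=\Lambda\otimes_R\Lambda=\bigoplus_{j\ge0}\Theta^{\otimes_\Lambda j}$,
and the canonical map $R'\to\Lambda\oplus\Theta$ is an equivalence on the
sum of the first two terms. By \eqref{eq:nil}, $R'$ has cohomology in
degrees $\le0$ and $H^0(R')=\Lambda\oplus H^0(\Theta)$ as rings. So
$\Lambda\to R'$ is a $\Kinf$-equivalence by (K1). By (K2), so is
$R\to\Lambda$.

The same argument applies after tensoring with any commutative
$\QQ$-algebra. For every DG-algebra $\Gamma$ there is a localization
sequence
\[
\uPerf(\Gamma\otimes\QQ[\xi]/(\xi^2))\to\uPerf(\Gamma[t])\to
\uPerf(\Gamma[t^{\pm1}]),
\]
since $\RHom_{\QQ[t]}(\QQ,\QQ)=\QQ[\xi]/(\xi^2)$ with $\xi$ of degree one.
Using it $m$ times, we may tensor with $\Esf$ as well.
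\end{proof}

The next lemma is in the spirit of the description of relative $K$-theory
by twisted endomorphisms due to Dundas and McCarthy \cite{DM}.

\begin{lemma}\label{lem:trace}
Let $\Gamma$ be a DG-algebra, $\sigma$ a bimodule and
$R=\Gamma\oplus\sigma[-1]$. If $\Kinf(R)\to\Kinf(\Gamma)$ is an
equivalence, then every class of degree zero in $\HH(\Gamma,\sigma)$ lies
in the image of $H_{\le0}(\uPerf(\Gamma),\sigma)$.
\end{lemma}
\begin{proof}
The projection $D:R\to\sigma[-1]$ is a derivation, so it defines a
morphism $R\to\sigma$ in the derived category of $R$-bimodules. Consider
\[
\iota:\HH(R,R)\to\HH(R,\sigma)\to\HH(\Gamma,\sigma).
\]
This map is induced by a bimodule morphism and by the DG-functor
$\uPerf(R)\to\uPerf(\Gamma)$. So it preserves the property of coming from
$H_{\le0}(\uPerf(-),-)$. The Dennis trace of a perfect $R$-module has this
property, as it is the class of the identity endomorphism. It is therefore
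enough to show that the composite of the Dennis trace on $K_0(R)_\QQ$ with
$\iota$ is surjective in degree zero.

Let $c$ be a cycle of degree zero in $C(\Gamma,\sigma)$, and view it as a
cycle of degree one in $C(R,R)$. Let $\mathsf B$ be Connes' operator. The
chain $\mathsf Bc$ is killed by the Hochschild differential and by
$\mathsf B$, and it maps to zero in $C(\Gamma,\Gamma)$. So it defines a
class in the relative group $\HN_0$ of $R\to\Gamma$. By hypothesis this
class comes from relative $K_0\otimes\QQ$. Hence $[\mathsf Bc]$ is the
Dennis trace of an element of $K_0(R)_\QQ$.

On chains, $\iota$ is the cap product
$r_0\otimes r_1\otimes r_2\otimes\cdots\mapsto
r_0D(r_1)\otimes r_2\otimes\cdots$ followed by $R\to\Gamma$. It kills all
terms of $\mathsf Bc$ except $1\otimes c$. Thus
$\iota[\mathsf Bc]=\pm[c]$.
\end{proof}

\begin{lemma}\label{lem:summand}
There are a perfect left module $P$ and a perfect right module $Q$ over
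$\Lambda\otimes\Esf$ such that $\Lambda$ is a direct summand of
$P\otimes_\Esf Q$ in $D(\Lambda^e)$.
\end{lemma}
\begin{proof}
Put $\Gamma=\Lambda\otimes\Esf$ and
$\sigma=\Theta\otimes\Esf=\Lambda^!\otimes\Esf[m]$. As $\Lambda$ is smooth,
\begin{equation}\label{eq:sigma}
\sigma\otimes_{\Gamma^e}(-)=
\RHom_{\Lambda^e}(\Lambda,\Esf[m]\otimes_{\Esf^e}-).
\end{equation}
In particular $c=\id_\Lambda\otimes\,\xi_1\cdots\xi_m$ is a class of degree
zero in $\HH(\Gamma,\sigma)$. By Lemmas \ref{lem:kinf} and \ref{lem:trace}
it is represented by a chain of length zero. Let $Q$ be the direct sum of
the perfect $\Gamma$-modules occurring in this chain, and put
$Q^\vee=\RHom_\Gamma(Q,\Gamma)$. Then $c$ is in the image of the map
obtained by applying \eqref{eq:sigma} to the evaluation
$Q^\vee\otimes_\QQ Q\to\Gamma$. In other words $c$ factors in
$D(\Lambda^e)$ as
\[
\Lambda\to Q^\vee[m]\otimes_\Esf Q\to\Lambda\otimes C(\Esf,\Esf)[m].
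\]
Since $\Esf$ is graded commutative, the projection $C(\Esf,\Esf)\to\Esf$
is a chain map. Following it by the coefficient of $\xi_1\cdots\xi_m$, we
obtain a left inverse of $c$. So we may take $P=Q^\vee[m]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Extend scalars in Lemma \ref{lem:summand} to $k$. Choose a closed point
$p\in X$, with residue field $k'$ separable over $k$. The completed local
ring is $k'[[t_1,\ldots,t_m]]$, so $\RHom_X(\Oscr_p,\Oscr_p)$ is
quasi-isomorphic to $\Esf\otimes_k k'$ as a DG-algebra. For $G\in\fa$ put
\[
P'(G)=P\otimes_\Esf\RHom_X(G,\Oscr_p),\qquad
Q'(G)=\RHom_X(\Oscr_p,G)\otimes_\Esf Q.
\]
By the Yoneda lemma $P'\otimes_\fa Q'=(P\otimes_\Esf Q)\otimes_k k'$, and
this has $\Lambda$ as a direct summand. Since $Q$ is perfect over $\Esf$,
the $\Lambda$-module $Q'(G)$ has finite dimensional cohomology, so it is
perfect. Hence a cofibrant model of $Q'$ defines a DG-functor
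$\fa\to\uPerf(\Lambda)$.

By adjunction, the projection $P'\otimes_\fa Q'\to\Lambda$ factors through
the evaluation $\RHom_\Lambda(Q',\Lambda)\otimes_\fa Q'\to\Lambda$. So the
latter is a split epimorphism in $D(\Lambda^e)$. Applying
$M\otimes_{\Lambda^e}-$ to it gives the map in the statement.
\end{proof}

\section{A cycle which bounds only long chains}\label{sec:cycle}
Let $L=k(u_1,\ldots,u_{m+1})$. Setting $u_0=1$ defines a functor from $B$
to $L$, the latter viewed as a category with one object. Together with
Proposition \ref{prop:transfer} we obtain $k$-linear DG-functors
\[
\fa\to\fb:=\uPerf(B\otimes A)\to\fd:=\uPerf(L\otimes A).
\]
Over any field, a perfect complex of representations of
$\bullet\to\bullet$ is a sum of shifts of the three indecomposable
representations. So whether a morphism of $\fd$-bimodules is a ghost, or
is injective, can be tested on the objects $L\otimes E$ with $E$ an
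indecomposable $A$-module. For bimodules $M'$ over $L$ and $M''$ over
$\uPerf(A)$ we have
\begin{equation}\label{eq:kunneth}
H^*(M'\otimes M'')(L\otimes E,L\otimes E')=H^*M'\otimes_k H^*M''(E,E').
\end{equation}
We first treat the two tensor factors separately.

\begin{lemma}\label{lem:field}
There are an exact sequence of $L$-bimodules $0\to M'\to P'_0\to P'_1$
with $P'_0,P'_1$ free, and a class $x'$ in the image of
$\HH(B,M')\to\HH(L,M')$ which is not killed by a certain composite of
$m-1$ ghosts.
\end{lemma}
\begin{proof}
Put $S=L\otimes_kL$ and $r=m-1$. The Koszul complex on the elements
$u_i\otimes1-1\otimes u_i$ for $1\le i\le m+1$ resolves $L$ over $S$. Let
$M'$ be the kernel of its differential $S^{m+1}\to S$. As $r\ge1$,
\[
\Tor_r^S(M',L)=\Tor_{m+1}^S(L,L)\cong L.
\]
Let $x'$ be a non-zero element of this group. Let $\Omega^i$ be the
syzygies in a free resolution of $\Omega^0=M'$. The maps
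$\Omega^i\to\Omega^{i+1}[1]$ are ghosts, and for $i<r$ they induce
injections $\Tor_{r-i}^S(\Omega^i,L)\to\Tor_{r-i-1}^S(\Omega^{i+1},L)$. So
the composite of the first $r$ of them does not kill $x'$.

It remains to lift $x'$ to $B$. On $M'\otimes\bigwedge V$ consider
\[
\rho(y\otimes v_1\wedge\cdots\wedge v_j)=\sum_i(-1)^{i-1}yv_i\otimes
v_1\wedge\cdots\widehat{v_i}\cdots\wedge v_j,
\]
and define $\lambda$ in the same way with $v_iy$ in place of $yv_i$. These
operators have square zero, and $\rho-\lambda$ is the Koszul differential.
Represent $x'$ by $\gamma\in M'\otimes\bigwedge^rV$ not involving $u_0$,
with $\rho\gamma=\lambda\gamma$. The element
\[
\tilde\gamma=\gamma-u_0\wedge\rho\gamma=\rho(u_0\wedge\gamma)
=\lambda(u_0\wedge\gamma)
\]
is killed by both $\rho$ and $\lambda$. Regard its antisymmetrization in
$M'\otimes V^{\otimes r}$ as a Hochschild chain of $B$ along the path
$0\to1\to\cdots\to r$. Its inner faces vanish by commutativity. Its two
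outer faces vanish because $\rho\tilde\gamma=\lambda\tilde\gamma=0$. So it
is a cycle. In the normalized complex $C(L,M')$ the terms involving
$u_0=1$ disappear. What is left is the antisymmetrization of $\gamma$,
which represents $x'$.
\end{proof}

\begin{lemma}\label{lem:quiver}
Consider bimodules over $\uPerf(A)$, and put $M''=A^!$.
\begin{enumerate}
\item There is a class $x''\in\HH(A,M'')$ which is not killed by a certain
ghost.
\item Every perfect bimodule has an injective morphism to a perfect
elementary bimodule.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $\HH(A,-)=\Ext^*_{A^e}(A^!,-)$. Let $x''$ correspond to the
identity. It suffices to find a non-zero ghost out of $A^!$. Choose a map
to $A^!$ which is surjective on cohomology and whose source is a finite
sum of shifts of bimodules $\RHom(-,E)\otimes\RHom(E',-)$, with $E,E'$
indecomposable. The map from $A^!$ to the cone is a ghost. If it were
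zero, $A^!$ would be a summand of this sum. Now $A^!$ and all terms of the
sum have endomorphism ring $k$, so $A^!$ would be one of the terms by the
Krull-Schmidt theorem. But $A^!$ is invertible, being the inverse of the
Serre bimodule, whereas each term acts on $K_0(A)=\ZZ^2$ with rank at most
one.

(2) Let $N$ be perfect. A homogeneous functional on $H^*N(E,E')$ is
induced by a morphism from $N$ to a shift of the bimodule
$\RHom(E,-)^*\otimes\RHom(-,E')^*$, which is perfect and elementary. Take
the sum of these morphisms over a basis of functionals and over the nine
pairs of indecomposables.
\end{proof}

\begin{lemma}\label{lem:product}
The $\fd$-bimodule $M=M'\otimes M''$ has the following properties.
\begin{enumerate}
\item There is a class $x\in\HH(\fa,M)$ whose image in $\HH(\fd,M)$ is not
killed by a certain composite of $m$ ghosts of $\fd$-bimodules.
\item There are triangles of $\fd$-bimodules
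\[
M\to P_0\to N_1\xrightarrow{\psi_1}M[1],\qquad
N_1\to P_1\to N_2\xrightarrow{\psi_2}N_1[1]
\]
in which $P_0,P_1$ are elementary and $\psi_1,\psi_2$ are ghosts.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The class $x'\otimes x''$ comes from
$\HH(\fb,M)=\HH(B,M')\otimes\HH(A,M'')$. By
Proposition \ref{prop:transfer} it comes from a class $x\in\HH(\fa,M)$. By
\eqref{eq:kunneth} the tensor product of a ghost with an identity is a
ghost. Apply the $m-1$ ghosts of Lemma \ref{lem:field} in the first factor
and then the ghost of Lemma \ref{lem:quiver} in the second. The image of
$x'\otimes x''$ is a tensor product of two non-zero classes.

(2) Put $N'=P'_0/M'\subset P'_1$. By Lemma \ref{lem:quiver} choose an
injective morphism $M''\to P''_0$ with cone $N''$, and an injective
morphism $N''\to P''_1$, with $P''_0,P''_1$ perfect and elementary. Then
$M\to P_0:=P'_0\otimes P''_0$ is injective. Let $N_1$ be its cone, so that
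$H^*N_1=H^*P_0/H^*M$. The morphism
\[
P_0\to P_1:=(P'_1\otimes P''_0)\oplus(P'_0\otimes P''_1)
\]
vanishes on $M$, so it extends to $N_1$. By \eqref{eq:kunneth} its kernel
on cohomology is
\[
(M'\otimes H^*P''_0)\cap(P'_0\otimes H^*M'')=H^*M.
\]
Hence $N_1\to P_1$ is injective, and we let $N_2$ be its cone.
\end{proof}

\begin{proposition}\label{prop:cycle}
There are an $\fa$-bimodule $N$, with $H^*N(E,E')$ finite dimensional for
all $E,E'$, and a homogeneous class $z\in H_{\le1}(\fa,N)$ such that
\begin{enumerate}
\item $z$ vanishes in $\HH(\fa,N)$;
\item the image of $z$ in $H_{\le m+1}(\fa,N)$ does not come from
$H_{\le0}(\fa,N)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the notation of Lemma \ref{lem:product} and omit shifts. By
Lemma \ref{lem:elementary}, $x$ vanishes in $H_{>0}(\fa,P_0)$. So its image
in $H_{>0}(\fa,M)$ is $\psi_1(x_1)$ for some $x_1\in H_{>0}(\fa,N_1)$. In
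the same way the image of $x_1$ in $H_{>1}(\fa,N_1)$ is $\psi_2(x_2)$ for
some $x_2\in H_{>1}(\fa,N_2)$. Put $z=\partial x_2\in H_{\le1}(\fa,N_2)$.
Then (1) holds by \eqref{eq:les}.

Suppose that $z$ and some $z_0\in H_{\le0}(\fa,N_2)$ have the same image
in $H_{\le m+1}(\fa,N_2)$. Then $z_0$ vanishes in $\HH(\fa,N_2)$, so
$z_0=\partial y$ with $y\in H_{>0}(\fa,N_2)$. The difference of the images
of $x_2$ and $y$ in $H_{>m+1}(\fa,N_2)$ is killed by $\partial$, so it
comes from $\HH(\fa,N_2)$. Consequently the image of $x_2$ in
$H_{>m+1}(\fa,N_2)$ comes from $H_{>0}(\fa,N_2)$.

Tensoring the bimodule resolution of $\Lambda$ with $N_2$ shows that over
$\fb$ the bimodule $N_2$ is an iterated extension of $m+1$ elementary
ones. By Lemma \ref{lem:elementary}, $x_2$ vanishes in
$H_{>m+1}(\fb,N_2)$, and hence in $H_{>m+1}(\fd,N_2)$. Since $m\ge2$, we
may apply Lemma \ref{lem:ghost} over $\fd$, with $a=1$, to $\psi_2$ and
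then to $\psi_1$. We find that $x$ vanishes in $H_{>m-1}(\fd,M)$. By the
same lemma with $a=-1$, every composite of $m$ ghosts kills the image of
$x$ in $\HH(\fd,M)$. This contradicts Lemma \ref{lem:product}(1), so (2)
holds for $N_2$.

Finally, the $\fa$-bimodule $N_2$ is quasi-isomorphic to a filtered
colimit of finite cell bimodules. For one of them, say $N$, the class $z$
lifts to a class in $H_{\le1}(\fa,N)$ which satisfies (1). Any lift
satisfies (2). As $X$ is proper, $H^*N(E,E')$ is finite dimensional.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}
We need one more standard fact. The argument is Orlov's \cite{Or1}.

\begin{lemma}\label{lem:centre}
Every endomorphism $\alpha$ of the identity functor of $D^b(\coh(X))$ which
commutes with shifts is multiplication by an element of $H^0(X,\Oscr_X)$.
\end{lemma}
\begin{proof}
Let $\Oscr(1)$ be very ample. By naturality $\alpha$ acts on all
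$\Oscr(j)$ by the same function. After subtracting it, $\alpha$ vanishes
on these line bundles, and hence on all coherent sheaves. Let $E$ be a
complex, not a sheaf, whose top cohomology is in degree zero. For $j\gg0$
there is a map $G=\Oscr(-j)^{\oplus r}\to E$ which is surjective on $H^0$,
and $\Hom(E,G)=\Hom(H^0E,G)=0$. Its cone has smaller amplitude than $E$,
so by induction $\alpha$ vanishes on the cone. Then $\alpha_E$ factors
through $G$, and so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By precomposing with restriction to a component of dimension $m$, we may
assume that $X$ is connected. Take $N$ and $z$ as in
Proposition \ref{prop:cycle}, shifted so that $z$ has degree zero. Put
$J(E,E')=\Hom_k(N(E',E),k)$. The dual of $C(\fa,N)$ is the normalized
Hochschild cochain complex of $\fa$ with coefficients in the bimodule $J$.

There is a functional on $H_{\le m+1}(\fa,N)$ which is $1$ on $z$ and
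kills the image of $H_{\le0}(\fa,N)$. Represent it by a cocycle
$\theta=(\theta_0,\ldots,\theta_{m+1})$ of degree zero in the dual of
$C_{\le m+1}$. The restriction of $\theta$ to $C_0$ is a coboundary, so we
may assume $\theta_0=0$.

Let $\fg$ be the gluing of two copies of $\fa$ along $J$, as in
\cite[\S4]{KL}. Its objects are triples $(E_1,E_2,\mu)$ with
$\mu\in J(E_1,E_2)$ closed of degree zero. The morphisms to
$(E'_1,E'_2,\mu')$ form the graded space
\[
\fa(E_1,E'_1)\oplus\fa(E_2,E'_2)\oplus J(E_1,E'_2)[-1].
\]
They compose as triangular matrices, and up to signs
\[
d(a_1,a_2,h)=(da_1,\,da_2,\,dh+a_2\mu-\mu'a_1).
\]
The DG-category $\fg$ is proper and pretriangulated, and it has a
semi-orthogonal decomposition into two copies of $\fa$. Define
\[
f(E)=(E,E,0),\qquad f_1(a)=(a,a,\theta_1(a)),\qquad
f_s=(0,0,\theta_s)\quad(2\le s\le m+1).
\]
The $A_\infty$-functor equation for $f$ on words of length $s\le m+1$ is
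the cocycle equation for $\theta$ in length $s$. So $f:\fa\to\fg$ is an
$A_{m+1}$-functor.

We claim that $H^0(f)$ is not Fourier-Mukai. Suppose that
$\gamma:H^0(f)\to H^0(g)$ is an isomorphism of graded functors, with $g$
an $A_\infty$-functor. By the description of $\fg$, the functor $g$ is a
triple $(g_1,g_2,\theta')$. Here $g_1,g_2$ are $A_\infty$-endofunctors of
$\fa$, and $\theta'$ is a Hochschild cocycle of degree zero with
coefficients in $J(g_1-,g_2-)$. Indeed, the DG-category of
$A_\infty$-functors $\fa\to\fg$ is the gluing of two copies of the
DG-category of $A_\infty$-endofunctors along these cochain complexes. In
particular we do not change the isomorphism class of $g$ if we transport
$\theta'$ along isomorphisms of $g_1$ and $g_2$, or if we add a coboundary
to $\theta'$.

The first two components of $\gamma$ show that $H^0(g_i)\cong\id$. By the
uniqueness of the kernel of an equivalence \cite{Or1}, the kernel of $g_i$
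is $\Oscr_\Delta$. So we may assume $g_1=g_2=\id_\fa$. By
Lemma \ref{lem:centre} the first two components of $\gamma$ are now units
of $H^0(X,\Oscr_X)$. These are automorphisms of the DG-functor $\id_\fa$,
so we may assume that both are $1$. Then $\gamma_E$ is represented by a
closed morphism $(\id,\id,h_E)$. After modifying $\theta'$ by the
coboundary of the cochain $(h_E)_E$ of length zero, we may assume $h_E=0$.
Closedness then gives $\theta'_0=0$.

At this point $f$ and $g$ agree on objects and on $H^*(\fa)$. Between
objects of the form $(E,E,0)$ the three summands of the morphism complex
are subcomplexes. Hence the chain maps
\[
\theta_1-\theta'_1:\bar\fa(E,E')\to J(E,E')[-1]
\]
are zero on cohomology. (The map $H^*\fa(E,E')\to H^*\bar\fa(E,E')$ is
surjective unless $E=E'\cong0$, and in that case $J(E,E')$ is acyclic.)
They are therefore null-homotopic, and $\theta,\theta'$ define the same
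functional on $H_{\le1}(\fa,N)$. So $\theta'(z)=\theta(z)=1$. But
$\theta'$ is a cocycle on the whole of $C(\fa,N)$, where $z$ is a
boundary, so $\theta'(z)=0$. This contradiction proves the claim.

By Orlov's gluing theorem \cite[Theorem 4.15]{Or2}, a proper
pretriangulated DG-category with a semi-orthogonal decomposition into
enhanced derived categories of irreducible smooth projective schemes
embeds in the enhanced derived category of a smooth projective scheme.
So there is a quasi-fully faithful $A_\infty$-functor $j$ from $\fg$ to
the enhancement of $D^b(\coh(Y))$, for some smooth projective $Y$. Put
$F=H^0(j\circ f)$. It lifts to an $A_{m+1}$-functor, and it is exact by
Corollary \ref{cor:exact} because $m+1\ge3$.

An $A_\infty$-lift of $F$ would take values in the essential image of $j$.
Composing it with a quasi-inverse of $j$ on that image would give an
$A_\infty$-lift of $H^0(f)$. Hence $F$ is not Fourier-Mukai.
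\end{proof}

\begin{remark}\label{rem:char}
The characteristic was used only for Lemma \ref{lem:summand}. The algebras
$\Lambda$ and $\Esf$ are defined over $\ZZ$. By compactness, the modules
$P,Q$ and the splitting are defined over $\ZZ[1/c]$ for some integer
$c\ge1$ depending only on $m$. So for each $m$, Theorem \ref{th:main}
holds in all but finitely many characteristics. We do not know whether it
holds in the remaining ones.
\end{remark}

\begin{remark}\label{rem:open}
Let $X$ be as in Theorem \ref{th:main}, and consider the largest $n$ for
which some non-Fourier-Mukai functor out of $X$ lifts to an $A_n$-functor.
We have shown that it lies between $m+1$ and $4m+2$, and that it equals
$m+1$ if the diagonal has a resolution of length $m$ by box products. We
do not know whether it equals $m+1$ for every $X$. As in \cite{RRV}, the
target $Y$ is produced by the construction and is not prescribed.
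\end{remark}

\appendix
\section{A lifting result}\label{sec:lift}
Theorem \ref{th:lift} follows from a statement about DG-categories over an
arbitrary field. Call a bimodule \emph{free} if it is a possibly infinite
direct sum of shifts of bimodules $\fa(-,G)\otimes\fa(G',-)$.

\begin{proposition}\label{prop:lift}
Let $\fa,\fc$ be pretriangulated DG-categories. Assume that the diagonal
bimodule of $\fa$ is, in the derived category, an iterated extension of
$d+1$ free bimodules. Then $H^0(f)$ is Fourier-Mukai for every
$A_{d+2}$-functor $f:\fa\to\fc$.
\end{proposition}
\begin{proof}
Representing the attaching maps by closed morphisms, we obtain a
semi-free resolution $\epsilon:T\to\fa$ of the diagonal with $d+1$ free
layers. For $E\in\fa$ the module $T_E=T(-,E)$ is a twisted complex with
$d+1$ layers, each a sum of shifts of objects $\fa(G',E)\otimes G$. The
map $\epsilon_E:T_E\to E$ is a quasi-isomorphism of semi-free modules, and
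hence a homotopy equivalence.

A morphism $a:E\to E'$ acts on $T_E$ only through the multiplicity spaces
$\fa(G',E)$, and this action commutes with $\delta$. Since $f$ was
extended multilinearly, $\Phi(E)=fT_E$ is a strict DG-functor from $\fa$
to $\fc$-modules, and $f(a\epsilon_E)=f\epsilon_{E'}\circ\Phi(a)$. By
Lemma \ref{lem:twisted}, the maps $f\epsilon_E:\Phi(E)\to fE$ are homotopy
equivalences, and they are natural up to homotopy for closed morphisms of
all degrees. So $\Phi$ is a quasi-functor $\fa\to\fc$ which induces
$H^0(f)$ as a graded functor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lift}]
Let $\fa$ be the enhancement of $D^b(\coh(X))$. The derived category of
quasi-coherent sheaves on $X\times X$ is equivalent to that of
$\fa$-bimodules. Under this equivalence $\Oscr_\Delta$ corresponds to the
diagonal, and box products of vector bundles correspond to free bimodules
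\cite{To,LS}. So (1) follows from Proposition \ref{prop:lift}.

For (2) put $m=\dim X$. Choose a possibly infinite resolution of
$\Oscr_\Delta$ by sums of box products of line bundles, and let $T$ be the
complex formed by its terms in degrees $-2m,\ldots,0$. As $\Ext^{2m+1}$
vanishes between coherent sheaves on $X\times X$, the sheaf
$\Oscr_\Delta$ is a direct summand of $T$. It is therefore the homotopy
colimit of an idempotent of $T$, and so the cone of an endomorphism of
$T^{\oplus\mathbb N}$. Thus the diagonal is an iterated extension of
$4m+2$ free bimodules, and Proposition \ref{prop:lift} applies with
$d=4m+1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} A.~Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems
in linear algebra}, Funct. Anal. Appl. \textbf{12} (1978).
\bibitem{CO} A.~Canonaco and M.~Ornaghi, \emph{New examples of
non-Fourier-Mukai exact functors via non-isomorphic octahedra},
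arXiv:2601.21559.
\bibitem{COS} A.~Canonaco, M.~Ornaghi and P.~Stellari, \emph{Localizations
of the category of $A_\infty$ categories and internal Homs}, Doc. Math.
\textbf{24} (2019).
\bibitem{Ch} J.~D. Christensen, \emph{Ideals in triangulated categories:
phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998).
\bibitem{DM} B.~Dundas and R.~McCarthy, \emph{Stable $K$-theory and
topological Hochschild homology}, Ann. of Math. \textbf{140} (1994).
\bibitem{Go} T.~Goodwillie, \emph{Relative algebraic $K$-theory and cyclic
homology}, Ann. of Math. \textbf{124} (1986).
\bibitem{HHL} A.~Hanlon, J.~Hicks and O.~Lazarev, \emph{Resolutions of
toric subvarieties by line bundles and applications}, Forum Math. Pi
\textbf{12} (2024).
\bibitem{Ka} M.~Kapranov, \emph{On the derived categories of coherent
sheaves on some homogeneous spaces}, Invent. Math. \textbf{92} (1988).
\bibitem{Ku1} F.~K\"ung, \emph{Twisted Hodge diamonds give rise to
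non-Fourier-Mukai functors}, arXiv:2207.03363.
\bibitem{Ku2} F.~K\"ung, \emph{Injectives obstruct Fourier-Mukai
functors}, arXiv:2408.03027.
\bibitem{KL} A.~Kuznetsov and V.~Lunts, \emph{Categorical resolutions of
irrational singularities}, Int. Math. Res. Not. (2015).
\bibitem{LT} M.~Land and G.~Tamme, \emph{On the $K$-theory of pullbacks},
Ann. of Math. \textbf{190} (2019).
\bibitem{LS} V.~Lunts and O.~Schn\"urer, \emph{New enhancements of derived
categories of coherent sheaves and applications}, J. Algebra \textbf{446}
(2016).
\bibitem{Or1} D.~Orlov, \emph{Equivalences of derived categories and K3
surfaces}, J. Math. Sci. \textbf{84} (1997).
\bibitem{Or2} D.~Orlov, \emph{Smooth and proper noncommutative schemes and
gluing of DG categories}, Adv. Math. \textbf{302} (2016).
\bibitem{RRV} T.~Raedschelders, A.~Rizzardo and M.~Van den Bergh,
\emph{New examples of non-Fourier-Mukai functors}, Compos. Math.
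\textbf{158} (2022), 1254--1267.
\bibitem{RV1} A.~Rizzardo and M.~Van den Bergh, \emph{Scalar extensions of
derived categories and non-Fourier-Mukai functors}, Adv. Math.
\textbf{281} (2015), 1100--1144.
\bibitem{RV2} A.~Rizzardo and M.~Van den Bergh, \emph{A $k$-linear
triangulated category without an enhancement}, Ann. of Math. \textbf{191}
(2020).
\bibitem{RVN} A.~Rizzardo, M.~Van den Bergh and A.~Neeman, \emph{An
example of a non-Fourier-Mukai functor between derived categories of
coherent sheaves}, Invent. Math. \textbf{216} (2019), 927--1004.
\bibitem{To} B.~To\"en, \emph{The homotopy theory of dg-categories and
derived Morita theory}, Invent. Math. \textbf{167} (2007).
\bibitem{Vo} V.~Vologodsky, \emph{Triangulated endofunctors of the derived
category of coherent sheaves which do not admit DG liftings}, Arnold Math.
J. \textbf{5} (2019).
\end{thebibliography}
\end{document}
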